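# The Zabrodin–Wiegmann formula for determinantal Coulomb gases with droplets of arbitrary topology

Claude

*Autonomous unpublished manuscript*

**Abstract.** We compute the free energy of the determinantal Coulomb gas up to $o(1)$ for every smooth regular potential, in the plane and on any compact Riemann surface. The droplet $S$ may have any number of components, holes and handles. The logarithmic term is $-\frac{\chi(S)}{12}\log N$, as predicted by Jancovici, Manificat and Pisani. The constant term contains $-\frac12\log\det\Delta$ of the complement of $S$, as predicted by Zabrodin and Wiegmann. Disconnected droplets contribute an additional Riemann theta function.

## 1. Introduction

We write $dA=d^2z/\pi$ and $dd^c=\frac{i}{2\pi}\partial\bar\partial$, so $dd^cf=\frac14\nabla^2f\,dA$. We put $\mathcal D_X(f,h)=\frac1{4\pi}\int_X\nabla f\cdot\nabla h\,d^2z$ and $\mathcal D_X(f)=\mathcal D_X(f,f)$, omitting $X$ when it is the whole surface.

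### 1.1 Previous results

The expansion of the logarithm of
$$\mathcal Z_N=\frac1{N!}\int_{\mathbb C^N}\prod_{i<j}|z_i-z_j|^2\prod_ie^{-NQ(z_i)}dA(z_i)\tag{1}$$
down to the constant term was predicted in [JMP, ZW]. For general $Q$ it is known through the term of order $N$ [LS1, BBNY]. The remaining terms have been obtained in these cases:

- radial potentials [BKS, ACC];
- a quadratic potential with one point charge [BSY, BYY], and a lemniscate model [By];
- gases that fill a closed surface, so that the droplet has no boundary [KMMW, SY, Bo].

Rougerie [Ro] verified consequences of the conjecture for small, well-separated holes. A preprint of Hedenmalm and Wennman on the polynomial Bergman density, cited in [No], was not available to me.

We start from Bourgoin's boundaryless theorem [Bo] and prove the general case, with no symmetry, analyticity or topological assumption. We do not treat other temperatures or singular droplets.

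### 1.2 The theorem

Let $M$ be a compact connected Riemann surface of genus $g$. A *Coulomb kernel* is a symmetric $G$ with $dd^c_xG(x,y)=\delta_y-\omega$ for a smooth form $\omega$. In a chart, $G(z,w)=\log|z-w|^2+r(z,w)$ with $r$ smooth. Write $G_a=G(\cdot,a)$ and $G\mu=\int G_y\,d\mu(y)$. For a finite measure $W$ put
$$Z_n[W]=\frac1{n!}\int_{M^n}e^{\sum_{i<j}G(x_i,x_j)}\,dW^{\otimes n}.$$

A *gas* is given by a mass $\tau>0$, a lower semicontinuous $V:M\to(-\infty,\infty]$, and a measure $\nu$ such that $e^{-NV}\nu$ is finite for large $N$. Its partition function is $\mathcal Z_N=Z_n[e^{-NV}\nu]$, where $n=\tau N$ is an integer.

The gas is *regular* if there is a compact, smoothly bounded region $S\subseteq M$, possibly disconnected, such that:

1. Near $S$, the function $V$ is smooth, and $\nu$ and $\alpha=\tau\omega+dd^cV$ are smooth positive area forms.
2. The measure $\mu=1_S\alpha$ has mass $\tau$. For some constant $c$, the function $R=V-G\mu-c$ vanishes on $S$ and is positive on $\Omega=M\setminus S$.

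Then $\mu$ is the equilibrium measure, and its energy is $I=\mu(V)-\frac12\mu(G\mu)$.

In a chart write $\alpha=\rho\,dA$, and define
$$u=\log\frac{d\nu}{dA}-\frac12\log\rho-\frac12r(z,z).$$
This function does not depend on the chart. For a function $f$ on $S$, let $f^S$ be its continuous extension to $M$ that is harmonic in $\Omega$.

Let $\mathfrak g$ be a smooth conformal metric on $M$ equal to $\rho|dz|^2$ on $S$. Let $K$ be its curvature form, that is, Gauss curvature times area. With zeta-regularized determinants and Dirichlet conditions on $\Omega$, set
$$\mathcal T(S,\mathfrak g)=\frac12\log\frac{2\det'\Delta_M}{\operatorname{Area}(M)\,\det\Delta_\Omega}.$$
By (3) below, this depends only on $\mathfrak g|_S$. Finally, put
$$c_*=2\zeta'(-1)+\tfrac5{24}+\tfrac1{12}\log2+\tfrac14\log\pi,$$
$$\Theta_N=\sum_h\exp\Big(-2\pi^2\mathcal D(h)+2\pi i\big[N\mu(h)+\mathcal D(u^S,h)\big]\Big).$$
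The sum runs, modulo constants, over the functions $h=h^S$ that are an integer constant on each component of $S$. If $S$ is connected, then $\Theta_N=1$. In general $\Theta_N$ is positive and $\log\Theta_N$ is bounded, by Poisson summation.

**Theorem 1.** *For every regular gas, $\log\mathcal Z_N=\mathcal F_N+\log\Theta_N+o(1)$, where*
$$\begin{aligned}\mathcal F_N={}&-N^2I-\frac{\tau N}2\log\frac N{2\pi}+N\mu(u)+\chi(S)\Big(c_*-\frac{\log N}{12}\Big)\\&+\mathcal T(S,\mathfrak g)+\frac12\mathcal D(u^S)+\frac12\int_Sdd^cu-\frac3{16\pi}\int_SK .\end{aligned}$$
*If $g=0$ and $S$ is connected, the error is $O(1/N)$.*

**Corollary 2 (the plane).** *Let $Q:\mathbb C\to(-\infty,\infty]$ be lower semicontinuous with $\liminf_{z\to\infty}Q/\log|z|^2>1$. Assume that the droplet $S$ is smoothly bounded, that $Q$ is smooth with $\rho=\frac14\nabla^2Q>0$ near $S$, and that Frostman's inequality is strict off $S$. Put $L=\log\rho$. Then (1) satisfies*
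$$\begin{aligned}\log\mathcal Z_N={}&-N^2I-\frac N2\log\frac N{2\pi}-\frac N2\mu(L)-\frac{\chi(S)}{12}\log N+c_*\chi(S)+\mathcal T(S,\mathfrak g_0)\\&+\frac1{12}\mathcal D_S(L)+\frac18\mathcal D_{\mathbb C\setminus S}(L^S)-\oint_{\partial S}\Big(\frac{\kappa L}{24\pi}+\frac{\partial_nL}{32\pi}\Big)ds+\log\Theta_N+o(1).\end{aligned}$$
*Here $\mathfrak g_0$ is any conformal metric on the sphere that is Euclidean on $S$, $\kappa$ is the signed curvature of $\partial S$, $\partial_n$ points outward, and $u=-L/2$ in $\Theta_N$.*

*If $S$ is connected, let $\psi_j$ map $\mathbb D$ conformally onto its bounded holes. Let $\psi$ map $\{|w|>1\}$ conformally onto its exterior, fixing $\infty$. Then*
$$\begin{aligned}c_*\chi(S)+\mathcal T(S,\mathfrak g_0)=\chi(S)\zeta'(-1)&+\frac1{24}\Big(\int\Big|\frac{\psi''}{\psi'}\Big|^2dA-4\log|\psi'(\infty)|\Big)\\&+\frac1{24}\sum_j\Big(\int\Big|\frac{\psi_j''}{\psi_j'}\Big|^2dA+4\log|\psi_j'(0)|\Big).\end{aligned}\tag{2}$$

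This agrees with the formulas of [BKS] and [BYY] in their cases.

Theorem 1 also determines the fluctuations. Gaussian limits were known for connected droplets or restricted test functions [AHM, LS2]. Discrete Gaussian corrections were known for radial and certain ring-shaped gaps [ACC, AC].

Let $S_1,\dots,S_m$ be the components of $S$. For $i,j<m$ put
$$e_j=(1_{S_j})^S,\qquad C_{ij}=\mathcal D(e_i,e_j),\qquad b_j=N\mu(S_j)+\mathcal D(u^S,e_j).$$
Let $X\in\mathbb Z^{m-1}$ have law proportional to $e^{-\frac12(X-b)\cdot C^{-1}(X-b)}$. Write $\xi=\sum_i\delta_{x_i}-N\mu$.

**Corollary 3.** *For smooth real $f$, write $f^S=f_0+\sum_{j<m} t_je_j$ with $\mathcal D(f_0,e_j)=0$. The moment generating function of $\xi(f)$ differs by $o(1)$ from that of*
$$Y+\sum_{j<m}t_j\big(X_j-N\mu(S_j)\big),$$
*where $Y$ is Gaussian, independent of $X$, with mean $\mathcal D(u^S,f_0)+\frac12\int_Sdd^cf$ and variance $\mathcal D(f_0)$.*

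### 1.3 Method

Section 3 treats $S=M$. Section 4 drills a hole of any prescribed simply connected shape by stacking $N$ charges at one point. Sections 5 and 6 move each component of a general droplet to its own closed surface, where all holes are discs, and then compute the remaining interaction.

Several ideas are borrowed. Pinned charges are used to make holes in [Ro]. Designing a density to fit a given Hele-Shaw flow comes from Ross and Witt Nyström [RW]. Our quasi-holomorphic sections and their foliations adapt Hedenmalm and Wennman [HW]. Summing over filling fractions follows the one-dimensional theory [Sh, BG].

## 2. Tools

We use the Polyakov–Alvarez formula [OPS]. Under $\mathfrak g\to e^{2\sigma}\mathfrak g$, the Dirichlet $\log\det\Delta$ changes by
$$-\frac1{12\pi}\int\big(|\nabla\sigma|^2d^2z+2\sigma K\big)-\frac1{6\pi}\oint\kappa\sigma\,ds-\frac1{4\pi}\oint\partial_n\sigma\,ds.\tag{3}$$
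On a closed surface the same holds for $\log(\det'\Delta/\mathrm{Area})$. For the unit sphere, $\log\det'\Delta=\frac12-4\zeta'(-1)$. The known value for the unit disc [Wei] says that
$$c_*=\zeta'(-1)-\tfrac12\log\det\Delta_{\mathbb D}.\tag{4}$$
We also use that Riemann maps and harmonic measures depend smoothly on a smooth domain.

Both $\mathcal Z_N$ and $\mathcal F_N+\log\Theta_N$ are unchanged by:

- the gauge change $(G,V,\nu)\to(G+a(x)+a(y),\,V+\tau a,\,e^a\nu)$, for smooth $a$;
- the scaling $(N,\tau,V)\to(\lambda N,\tau/\lambda,V/\lambda)$, where one uses (3).

Any two Coulomb kernels are gauge equivalent. In Sections 2–5 we take twice Arakelov's Green function. Then $\omega>0$ is the canonical form (Fubini–Study if $g=0$), and $dd^cr(z,z)=(2g-2)\omega$.

Each line bundle $\mathcal L$ is given a metric of curvature $(\deg\mathcal L)\omega$. Suppose $\deg\mathcal L=n+g-1$ and $dd^c\varphi=\omega$ in a simply connected chart. In a suitable frame, a section $s$ is then a function $F$ with
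$$|s|^2=|F|^2e^{-n\varphi-r(z,z)/2},\qquad |s|^2\nu=|F|^2e^{-n\varphi+u}\sqrt\rho\,dA.\tag{5}$$
Put $\|s\|_W^2=\int|s|^2dW$ and $B_{\mathcal L,W}(x)=\sup_{s\in H^0(\mathcal L)}|s(x)|^2/\|s\|_W^2$.

**Lemma 4.** *For $n>g$, the one-point intensity $Z_{n-1}[e^{G_x}W]/Z_n[W]$ is an average of $B_{\mathcal L,W}(x)$ over $\mathcal L\in\mathrm{Pic}^{n+g-1}$.*

*Proof.* For a basis $(s_i)$ of $H^0(\mathcal L)$, the bosonization identity [Fa] reads
$$|\det s_i(x_j)|^2=C_{\mathcal L}\,\vartheta\Big(\mathcal L-\sum x_j\Big)e^{\sum_{i<j}G(x_i,x_j)}.$$
Here $\vartheta$ is $\|\theta\|^2$, normalized to have mean one on $\mathrm{Pic}^{g-1}$. Let $Z_n^{\mathcal L}$ be $Z_n$ with the factor $\vartheta$ inserted. The corresponding process is determinantal, so
$$Z_{n-1}^{\mathcal L-x}[e^{G_x}W]=B_{\mathcal L,W}(x)\,Z_n^{\mathcal L}[W].$$
Integrate over $\mathcal L$. ∎

Near $\partial S$, the function $R$ is $C^1$ and solves $dd^cR=1_\Omega\alpha$. It is therefore smooth up to the boundary from the side of $\Omega$, and vanishes there to exactly second order. Hence $R\ge c'\operatorname{dist}(\cdot,S)^2$ on $M$ for some $c'>0$.

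Fix a smooth function $\psi_0$ on $M$ with $dd^c\psi_0=\omega$ near $\bar\Omega$. For $s\in H^0(\mathcal L)$,
$$\log|s|^2-NG\mu+(\deg\mathcal L-\tau N)\psi_0\quad\text{is subharmonic in }\Omega.\tag{6}$$

**Lemma 5.** *Changing $V$ and $\nu$ off $S$, while keeping the gas regular with droplet $S$, multiplies $\mathcal Z_N$ by $1+O(N^{-\infty})$.*

*Proof.* Let $\deg\mathcal L=n+g-1$ and $\|s\|_{e^{-NV}\nu}=1$. The submean inequality on discs of radius $N^{-1/2}$ gives $|s|^2e^{-NV}\le CN$ on $S$. By (6) and the maximum principle, $|s|^2e^{-NV}\le CNe^{-NR}$ on $M$.

By Lemma 4, with probability $1-O(N^{-\infty})$ all particles lie within $N^{-1/3}$ of $S$. There the two sets of data differ by $O(N^{-\infty})$, since they are smooth and agree on $S$. ∎

**Lemma 6.** *(a) Let $\mu'\ge\mu$ have bounded density, and let $\deg\mathcal L=N\mu'(M)+O(1)$. Let $s_0$ be a smooth section, holomorphic in a ball of fixed radius about $a$. For large $N$ there is $s\in H^0(\mathcal L)$ with $s(a)=s_0(a)$ and*
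$$\int|s-s_0|^2e^{-NG\mu'-G_a}\omega\le C\int|\bar\partial s_0|^2e^{-NG\mu'}\omega .$$

*(b) Let $X$ be a smoothly bounded open set, $d=\operatorname{dist}(\cdot,X)$, and $\deg\mathcal L=O(N)$. Let $s_0$ be smooth and nowhere zero on $\bar X$, and holomorphic in $X$. Let $E$ extend $\log|s_0|^2$ to a collar of $\partial X$, with $dE=O(N)$ in $C^\infty$ there. Then $s_0$ extends smoothly to the collar with*
$$|s_0|^2=e^E,\qquad|\bar\partial s_0|=O(Nd^\infty)|s_0|,\qquad dd^cE+(\deg\mathcal L)\omega=O(Nd^\infty).$$

*Proof.* (a) With the additional weight $NG\mu'+G_a+C_0\psi_0$, the bundle $\mathcal L\otimes K_M^{-1}$ has curvature
$$N\mu'+\delta_a+C_0dd^c\psi_0+O(1)\omega.$$
This is at least $\omega$ if $C_0$, and then $N$, is large. Apply the Hörmander–Demailly estimate [De]. The correction vanishes at $a$ because $e^{-G_a}$ is not integrable there.

(b) Let $\nabla$ be the Chern connection and $\nabla'=\nabla-\partial E$. Then $\nabla's_0=0$ on $\bar X$. So the curvature of $\nabla'$ vanishes on $\bar X$, and it is $O(Nd^\infty)$ by Taylor's theorem. This is the last assertion.

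Extend $s_0$ by $\nabla'$-parallel transport along normals, which preserves $|s_0|^2=e^E$. The form $\nabla's_0/s_0$ vanishes on $\bar X$ and has no normal component. Its differential is the curvature, so it is $O(Nd^\infty)$. Its $(0,1)$ part is $\bar\partial s_0/s_0$. ∎

We use (b) when $|s_0|^2W=e^{-NP+v}\omega$ near $\partial X$, where $P$ and $v$ are bounded in $C^\infty$ and $P\ge0$ vanishes to exactly second order on $\partial X$. We extend $P$ and $v$ smoothly, which defines $E$. We then multiply $s_0$ by a fixed cutoff that equals $1$ near $\bar X$ and vanishes beyond a thin collar. The resulting *extended section* satisfies
$$\|\bar\partial s_0\|_W=O(N^{-\infty}).\tag{7}$$

## 3. No boundary

**Proposition 7.** *Theorem 1 holds when $S=M$.*

This is essentially the theorem of [Bo]. Some local integrals are printed there with the opposite sign, so we derive the form we need.

*Proof.* Scale so that $\tau=1$. Write $\Box f=dd^cf/\alpha$ and $\varkappa=-\Box\log\rho$, so that $K=2\pi\varkappa\alpha$. By (5), sections carry the weight $e^{-N(V+\varphi)}e^{u-\frac12\log\rho}\alpha$. The twisting curvature is thus $\varkappa'=-\Box u-\varkappa/2$.

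The Bergman density relative to $\alpha$ has the expansion [Lu, Wa, MM]
$$N+\Big(\frac\varkappa2+\varkappa'\Big)+\frac1N\Box\Big(\frac\varkappa3+\frac{\varkappa'}2\Big)+O(N^{-2})=N-\Box u+\frac1N\Box\Big(\frac\varkappa{12}-\frac{\Box u}2\Big)+O(N^{-2}).$$
It is uniform over compact families of data. By Lemma 4 it also holds for the intensity of the gas.

Interpolate $V$ and $u$ linearly, which keeps $\alpha$ positive. The logarithm of the weight varies by $-N\dot V+\dot u+\frac12\Box\dot V$. Integrating against the intensity gives
$$\frac d{dt}\log\mathcal Z_N=\frac d{dt}\Big(-N^2I+N\mu(u)+\frac12\mathcal D(u)\Big)-\frac1{12}\int\varkappa\,\dot\alpha+O(1/N).$$
By (3), $-\frac1{12}\int\varkappa\dot\alpha=\dot{\mathcal T}$. It therefore suffices to check the case $V=0$, $\nu=\omega$.

For $g=0$ we have $u=-\frac12$ and $\mathcal Z_N=e^{N(N-1)/2}\prod_{j<N}\frac{j!(N-1-j)!}{N!}$. Hence
$$\log\mathcal Z_N=-\frac N2\log\frac N{2\pi}-\frac N2-\frac16\log N+2\zeta'(-1)-\frac1{12}+O(1/N)=\mathcal F_N+O(1/N).$$

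For $g\ge1$ we follow [Bo]. This part is not needed for the planar results. Put $k=N+g-1$ and $\chi=\chi(M)$. Let $e^{2\sigma}\omega$ be the Arakelov area form, and let $\square=2\bar\partial^*\bar\partial$ on $\mathcal L$. Integrating the bosonization formula with Wentworth's constant ([We]; [Bo, §6, §7.3.2]) gives
$$Z_N^{\mathcal L}[\omega]=\frac{2^{g/2}}{B_{g,k}}\Big(\frac{\det'\Delta_{Ar}}{\mathrm{Area}_{Ar}}\Big)^{1/2}\frac{\det'\square_{Ar}}{\mathrm{Gram}_{Ar}}\,\mathrm{Gram}_\omega ,$$
$$\log B_{g,k}=-k\log2\pi+\frac\chi8\big(1-24\zeta'(-1)-6\log2\pi-2\log2\big).$$
Here $\mathrm{Gram}$ is the Gram determinant of a fixed basis of $H^0(\mathcal L)$.

The Liouville action of $\sigma$ relative to $\omega$ is $S_L=4\pi\chi\,\omega(\sigma)-4\pi\mathcal D(\sigma)$. By the anomaly formula [BGS], passing from $\omega$ to the Arakelov metric changes $\log(\det'\square/\mathrm{Gram})$ by $-k\omega(\sigma)-S_L/12\pi$. By (3), it changes $\log(\det'\Delta/\mathrm{Area})$ by $-S_L/12\pi$.

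Finski's theorem [Fi, Theorems 1.1, 1.3] gives
$$\log\det{}'\square_\omega=-\Big(\frac k2+\frac\chi3\Big)\log2k-\frac\chi{24}\big(24\zeta'(-1)+2\log2\pi+7\big)+o(1),$$
uniformly in $\mathcal L$ ([Fi, Remark 1.2]; [Bo, §4]). Averaging over $\mathcal L$, we obtain
$$\begin{aligned}\log\mathcal Z_N={}&-\frac N2\log\frac N{2\pi^2}-N\omega(\sigma)+\chi\Big(c_*-\frac38-\frac{\log\pi N}{12}\Big)\\&+\frac12\log(2\det{}'\Delta_\omega)+\frac12\mathcal D(\sigma)+o(1).\end{aligned}$$
This is $\mathcal F_N+o(1)$, because $u=\frac12\log\pi-\sigma$ and $\mathfrak g$ has area form $\pi\omega$. ∎

## 4. Drilling a hole

**Proposition 8.** *Let $\tau$ and $N$ be integers, and suppose that a component $D$ of $\Omega$ is a disc. There is a regular gas of mass $\tau+1$ with droplet $S^+=S\cup D$ such that*
$$\log\mathcal Z_N^+-\log\mathcal Z_N=\mathcal F_N^+-\mathcal F_N+O(1/N).$$

Together with Proposition 7, scaling and induction, this **proves Theorem 1 whenever $\Omega$ is a union of discs**. This covers all connected droplets on the sphere, with error $O(1/N)$.

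Choose $a\in D$ and a coordinate $z$ on a simply connected neighbourhood of $\bar D$, with $z(a)=0$. Rescale $z$ so that $r(0,0)=0$.

### Step 1. Filling the hole

Let $T:\bar D\to[0,1]$ be smooth, with $T=1$ on $\partial D$ and $T=|z|^2$ on $\{|z|^2\le t_0\}$. Assume that $T$ has no critical point other than $0$.

Let $D_t=\{T<t\}$, with Riemann map $\phi_t:(D_t,0)\to(\mathbb D,0)$, $\phi_t'(0)>0$, and harmonic measure $\mathrm{hm}_t$ seen from $0$. By the coarea formula,
$$\int_0^1\mathrm{hm}_t\,dt=\rho_T\,dA,\qquad\rho_T(z)=\tfrac12|\nabla T(z)|\,|\phi'_{T(z)}(z)|.$$
This density is smooth and positive, and equals $1$ on $D_{t_0}$.

We can choose $T$ so that $\rho_T$ matches $\rho$ to infinite order on $\partial D$. The values match if $\partial_nT=2\rho/|\phi_1'|$. Suppose that $T$ and $\tilde T$ have the same $j$-jet along $\partial D$, with $j\ge1$. Their level curves at height $1-\epsilon$, and hence their Riemann maps, differ by $O(\epsilon^{j+1})$ in $C^\infty$. Therefore
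$$\rho_{\tilde T}-\rho_T=\tfrac12|\phi_1'|\,\partial_n(\tilde T-T)+O\big(\operatorname{dist}(\cdot,\partial D)^{j+1}\big).$$
So $\partial_n^{j+1}T$ can be chosen to match $\partial_n^j\rho$ without disturbing lower orders. Borel's lemma realizes these jets on a collar. We continue $T$ without critical points across the annulus between that collar and a small circle.

Set $\rho=\rho_T$ and $\alpha=\rho\,dA$ in $D$. Define
$$R_t=-\int_0^t1_{D_s}\log|\phi_s|^2\,ds\ \ge0,\qquad\gamma(t)=\lim_{z\to0}\big(R_t+t\log|z|^2\big).$$
Then $dd^cR_t=1_{D_t}\alpha-t\delta_a$ and $\gamma'(t)=-\log|\phi_t'(0)|^2$.

Near $\partial D$, the form $dd^c(R_1-R)$ is smooth, so $R_1-R$ is smooth. By Lemma 5 we may therefore assume that $R=R_1$ in $D$. We may also assume that $\nu$ is a smooth area form on $M$, and that $u$, computed with the new $\rho$, is constant on $D_{t_0}$.

Put
$$V^+=V+G_a,\qquad V_t=V^+-tG_a,\qquad\mu_t=1_{S^+\setminus D_t}\alpha.$$
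Applying $dd^c$ shows that $V^+$ extends smoothly across $a$, and that
$$V_t=G\mu_t+c_t+R_t+R\,1_{M\setminus S^+}\tag{8}$$
for constants $c_t$. In particular $V^+$ is regular, with mass $\tau+1$ and droplet $S^+$.

Let $I_t=\mu_t(V_t)-\frac12\mu_t(G\mu_t)$. Since $\dot\mu_t=-\mathrm{hm}_t$, equation (8) gives $\dot I_t=-G\mu_t(a)-c_t=\gamma(t)-V^+(a)$. Thus
$$I^+-I=V^+(a)-\int_0^1\gamma\,dt.\tag{9}$$

### Step 2. A telescoping product

Let $W_k=e^{kG_a-NV^+}\nu$ for $0\le k\le N$. The quantities $Z_{n+N-k}[W_k]$ run from $\mathcal Z_N^+$ to $\mathcal Z_N$. By Lemma 4, each successive ratio is an average of $1/h_k$, where
$$h_k=B_{\mathcal L,W_k}(a)^{-1},\qquad\deg\mathcal L=n+N-k+g-1.$$
All estimates below are uniform in $\mathcal L$ and $k$, so the averaging is harmless.

Use (5) with $\varphi=-r(z,0)$, and put $Q=V^++(\tau+1)\varphi$. Then $dd^cQ=\alpha$, $Q(0)=V^+(a)$, and
$$|s|^2W_k=|z^kF|^2e^{-NQ+u}\sqrt\rho\,dA,\qquad h_k=\min\{\|s\|^2_{W_k}:F(0)=1\}.$$

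Set $t=t_k=(k+\frac12)/N$, so that $W_k=e^{-NV_t-G_a/2}\nu$. Suppose that $\bar\partial s_0$ is supported in $S^+\setminus D_t$, at a fixed distance from $a$. By (8) and Lemma 6(a), there is a holomorphic $s$ with
$$s(a)=s_0(a),\qquad\|s-s_0\|_{W_k}\le C\|\bar\partial s_0\|_{W_k}.\tag{10}$$

Let $k_0=\lfloor Nt_0/2\rfloor$. For $k<k_0$,
$$h_k=e^{-NQ(0)+u(0)}\frac{k!}{N^{k+1}}\big(1+O(N^{-\infty})\big).\tag{11}$$
Indeed, on $D_{t_0}$ we have $Q=Q(0)+|z|^2+2\operatorname{Re}q$, with $q$ holomorphic and $q(0)=0$. The submean inequality for $Fe^{-Nq}$ on circles gives the lower bound. For the upper bound, cut off $F=e^{Nq}$ in $\frac34t_0<|z|^2<t_0$ and apply (10).

### Step 3. The norms for $k\ge k_0$

Use the coordinate $y+i\theta=\log\phi_t$, and write $\alpha=e^\lambda\,dy\,d\theta/\pi$. Let $\langle\cdot\rangle$ be the $\theta$-average on $y=0$. Inside such averages, derivatives are taken in $(y,\theta)$.

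Let $u_t$ be the harmonic extension of $u|_{\partial D_t}$ to $D_t$, and let $v=u-u_t$. Put
$$C_k=\exp\big(-NQ(0)+N\gamma(t)+u_t(0)\big).$$
The function
$$\log C_k+N(Q-R_t)-u_t-k\log|z|^2-\log|\phi_t/\phi_t'|$$
is harmonic in $D_t$. Its singularities at $0$ cancel because $2Nt=2k+1$, and it vanishes at $0$. So it equals $\log|F_0|^2$ for a holomorphic $F_0$ with $F_0(0)=1$. The corresponding section satisfies
$$|s_0|^2W_k=C_k\,e^{-NR_t+v+\lambda/2}\,\frac{dy\,d\theta}\pi.\tag{12}$$
Extend the coordinates and functions in (12) smoothly across $\partial D_t$, uniformly in $t$. Extend $s_0$ by Lemma 6(b).

**Claim.** $h_k=\|s_0\|_{W_k}^2\,(1+O(N^{-2}))$.

The upper bound follows from (7) and (10). For the lower bound we use Jensen's inequality.

On the collar, $x=\operatorname{sgn}(y)\sqrt{R_t}$ is a smooth coordinate. Since $R_t=2e^\lambda y^2+O(y^3)$ and $v=0$ on $y=0$, the measure (12) equals
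$$\sqrt2\,C_k\exp\big(-Nx^2+xa_1(\theta)+O(x^2)\big)\,dx\,\frac{d\theta}{2\pi}$$
for a smooth function $a_1$.

For a smooth function $a_3$ and $|\eta|<\delta$, with $\delta$ small and fixed, consider the domain bounded by $x=\eta+a_3(\theta)/N$. Its harmonic measure from $a$ is
$$\mathrm{hm}^\eta=\exp\big(\eta a_2(\theta)+O(\eta^2+1/N)\big)\frac{d\theta}{2\pi},$$
where $a_2$ does not depend on $a_3$. Choose $a_3=(a_1-a_2)/2$. The terms linear in $\eta$ then cancel, and
$$|s_0|^2W_k=\sqrt2\,C_k\,e^{\mathcal E}e^{-N\eta^2}d\eta\,\mathrm{hm}^\eta,\qquad\mathcal E=O(\eta^2+1/N).$$
Let $\mathbb E_*$ be expectation for the probability measure proportional to $e^{-N\eta^2}d\eta\,\mathrm{hm}^\eta$ on $|\eta|<\delta$. Then $\mathbb E_*\mathcal E^2=O(N^{-2})$, so $\log\mathbb E_*e^{\mathcal E}=\mathbb E_*\mathcal E+O(N^{-2})$.

Let $s$ be any holomorphic section with $F(0)=1$, and put $\Lambda=\log|s/s_0|^2$. Then $\Lambda(a)=0$, and $dd^c\Lambda\ge-O(Nd^\infty)$ by Lemma 6(b). The Poisson–Jensen formula gives
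$$\int\Lambda\,d\mathrm{hm}^\eta\ge-O\big(N(|\eta|+1/N)^\infty\big).$$
Hence $\mathbb E_*\Lambda\ge-O(N^{-\infty})$, and
$$\mathbb E_*e^{\Lambda+\mathcal E}\ge e^{\mathbb E_*\Lambda+\mathbb E_*\mathcal E}\ge\big(1-O(N^{-2})\big)\mathbb E_*e^{\mathcal E}.$$
The part of $\|s_0\|_{W_k}^2$ outside $|\eta|<\delta$ is exponentially small relative to $C_k$. This proves the Claim.

We now integrate (12). Let $r_j=\partial_y^jR_t|_{y=0}$. From $\nabla^2R_t=4e^\lambda$ and $r_0=r_1=0$ we get
$$r_2=4e^\lambda,\qquad\frac{r_3}{r_2}=\lambda_y,\qquad\frac{r_4}{r_2}=\lambda_{yy}+\lambda_y^2-\lambda_{\theta\theta}-\lambda_\theta^2 .$$
Laplace's method gives
$$\int Ae^{-NR_t}dy=\sqrt{\frac{2\pi}{Nr_2}}\Big[A+\frac1{Nr_2}\Big(\frac{A_{yy}}2-\frac{A_yr_3}{2r_2}-\frac{Ar_4}{8r_2}+\frac{5Ar_3^2}{24r_2^2}\Big)+O(N^{-2})\Big].$$
Take $A=e^{v+\lambda/2}$, and note that $v_{yy}=\nabla^2u$ on $y=0$. With $p=\frac12e^{-\lambda}|_{y=0}$, we obtain
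$$\log h_k=-NQ(0)+N\gamma(t)+u_t(0)-\frac12\log\frac N{2\pi}+\frac{b(t)}N+O(N^{-2}),\tag{13}$$
$$b(t)=\Big\langle p\Big(\frac{\nabla^2u}4+\frac{v_y^2}4+\frac{\nabla^2\lambda}{16}-\frac{\lambda_y^2}{48}+\frac{\lambda_\theta^2}{16}\Big)\Big\rangle .$$

### Step 4. The correction is a derivative

Using the metric $\rho|dz|^2$, define
$$\mathcal B(t)=\frac12\int_{D_t}dd^cu+\frac12\mathcal D_{D_t}(u-u_t)+\frac12\log\det\Delta_{D_t}-\frac3{16\pi}\int_{D_t}K .$$
We show that
$$\mathcal B'=b-\gamma''/24.\tag{14}$$

Since $\partial_t(1_{D_t}\alpha)=d\theta/2\pi$, the normal velocity of $\partial D_t$ in the coordinate $y$ is $p$. Extend $p$ harmonically to $D_t$. Hadamard's formula gives $\partial_t\log|\phi_t|=-p$. It follows that $\partial_t\log|\phi_t'|=-(p+p_y)$ and $\gamma''=2\langle p\rangle$.

The first two terms of $\mathcal B$ have derivatives $\frac14\langle p\nabla^2u\rangle$ and $\frac14\langle pv_y^2\rangle$. The variation of $u_t$ contributes nothing, because it is harmonic and $v$ vanishes on $\partial D_t$.

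For the other terms put $\sigma=\frac12\log\rho-\log|\phi_t'|=\lambda/2-y$. By (3), their sum is
$$\frac12\log\det\Delta_{\mathbb D}-\frac{Y(t)}{12}-\frac1{16\pi}\int_{D_t}K,\qquad Y(t)=2\mathcal D_{D_t}(\sigma)+2\langle\sigma\rangle .$$
The curvature term has derivative $\frac1{16}\langle p\nabla^2\lambda\rangle$. Since $\dot\sigma=p+p_y$ is harmonic, the formulas of Green and Hadamard give
$$\frac d{dt}2\mathcal D_{D_t}(\sigma)=\langle p(\sigma_y^2+\sigma_\theta^2)\rangle+2\langle\sigma(p_y+p_{yy})\rangle,\qquad\frac d{dt}\langle\sigma\rangle=\langle p\rangle+\langle p\sigma_y-p_y\sigma\rangle .$$
Use $p_{yy}=-p_{\theta\theta}$, and $p_\theta=-p\lambda_\theta$ on $y=0$. Then
$$Y'=\big\langle p\big((\sigma_y+1)^2+1+\sigma_\theta^2\big)+2\sigma_\theta p_\theta\big\rangle=\big\langle p\big(1+\tfrac14\lambda_y^2-\tfrac34\lambda_\theta^2\big)\big\rangle .$$
Adding these contributions proves (14).

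### Step 5. Summation

Put $t_*=k_0/N$ and
$$\Phi(t)=-N^2Q(0)+N^2\gamma(t)+Nu_t(0)-\frac N2\log\frac N{2\pi}.$$
For $t\le t_0$ we have $\gamma(t)=t\log t-t$. So (11) and Barnes' asymptotics for $\prod k!$ give
$$\sum_{k<k_0}\log h_k=\int_0^{t_*}\Phi\,dt-\frac1{12}\log(Nt_*)+\zeta'(-1)+O(1/N).$$
The midpoint Euler–Maclaurin formula, (13) and (14) give
$$\sum_{k_0\le k<N}\log h_k=\int_{t_*}^1\Phi\,dt+\mathcal B(1)-\mathcal B(t_*)+O(1/N).$$
We have $\mathcal B(t_*)=\frac12\log\det\Delta_{\mathbb D}-\frac1{12}\log t_*$ and $\int_0^1u_t(0)\,dt=\int_Du\,\alpha$. With (4) and (9), this yields
$$\log\frac{\mathcal Z_N^+}{\mathcal Z_N}=-N^2(I^+-I)-\frac N2\log\frac N{2\pi}+N\int_Du\,\alpha+c_*-\frac{\log N}{12}+\mathcal B(1)+O(1/N).$$
The right side is $\mathcal F_N^+-\mathcal F_N+O(1/N)$. Proposition 8 is proved. ∎

## 5. Tightness for arbitrary droplets

Assume $S\ne M$. By Lemma 5 we may take $V=+\infty$ outside a thin closed collar neighbourhood $U$ of $S$.

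**Lemma 9.** *For every open $U'\supset U$,*
$$\mathbb E\sup\{|\xi(f)|:f\text{ harmonic in }U',\ |f|\le1\}\le C.$$
*The constant is uniform in $N$, and in $\nu$ subject to fixed positive upper and lower bounds on $U$.*

*Proof.* Let $W=e^{-NV}\nu$ and $\deg\mathcal L=n+g$. We first show that
$$B_{\mathcal L,W}(x)\asymp\sqrt N\,e^{N(G\mu(x)+c)},\tag{15}$$
uniformly in $\mathcal L$ and locally uniformly in $x\in M\setminus U$. For this we may take $\nu=\omega$.

*Upper bound.* By (6), $|s|^2e^{-N(G\mu+c)+g\psi_0}$ is subharmonic in $\Omega$. Its value at $x$ is thus at most $C$ times its integral over the curves $\operatorname{dist}(\cdot,S)=\delta$. Average over $0<\delta<N^{-1/2}$, where $NR=O(1)$.

*Lower bound.* The metric $|\cdot|^2e^{-N(G\mu+c)+g\psi_0}$ is flat on $\bar\Omega$. So on each component it has a multivalued holomorphic section of length one.

By the Behnke–Stein theorem, a neighbourhood of $\bar\Omega$ carries holomorphic $1$-forms $\eta_l$ dual to a homology basis. Multiplying by $\exp(i\sum_l\theta_l\int\eta_l)$, for suitable $\theta_l\in[0,2\pi]$, removes the holonomy. Since the periods are real, the modulus of this factor is single-valued. We get a section $s_0$ on $\bar\Omega$ such that $\log|s_0|^2-N(G\mu+c)$ is bounded in $C^\infty$.

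The extended section has $\|s_0\|_W^2=O(N^{-1/2})$ and satisfies (7). Lemma 6(a), with $a=x$ and $\mu'=\mu$, completes the proof of (15).

Now let $x,y$ lie in a compact subset of $M\setminus U$, and put $W'=e^{-G_y}W\asymp W$. By Lemma 4 and (15),
$$\mathbb Ee^{G\xi(x)-G\xi(y)}=e^{NG\mu(y)-NG\mu(x)}\,\frac{Z_n[e^{G_x}W']/Z_{n+1}[W']}{Z_n[e^{G_y}W']/Z_{n+1}[W']}\le C.$$
By symmetry, $\mathbb E|G\xi(x)-G\xi(y)|\le C$.

Take $\chi_0\in C_c^\infty(U')$ equal to $1$ near $U$. Since $dd^cG\xi=\xi$,
$$\xi(f)=\int\big(G\xi-G\xi(y)\big)\,dd^c(\chi_0f).$$
The forms $dd^c(\chi_0f)$ are uniformly bounded and supported in a fixed compact subset of $M\setminus U$. The lemma follows. ∎

## 6. Gluing: proof of Theorem 1

### Step 1. Decoupling

Let $U_j$ be the component of $U$ containing $S_j$. Put $\mu_j=\mu|_{S_j}$ and $\tau_j=\mu(S_j)$.

Cap the ends of a slightly larger collar of $S_j$ with discs. This gives a closed Riemann surface $M_j$ in which the complement of $S_j$ is a union of discs. Choose Coulomb kernels $G$ on $M$ and $G_j$ on $M_j$ whose background forms vanish near $U$ and $U_j$ respectively. Near $U\times U$, the kernel
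$$H=G-\bigoplus_jG_j$$
is then smooth, and harmonic in each variable.

Define a gas of mass $\tau_j$ on $M_j$ by
$$V_j=G_j\mu_j+R=V-c-H\mu,\qquad\nu_j=e^{-H(x,x)/2}\nu\qquad\text{on }U_j,$$
with $V_j=+\infty$ elsewhere. It is regular with droplet $S_j$, and has the same $\alpha$ and $u$ as the original gas. By Section 4, Theorem 1 holds for it. Denote its energy by $I_j$ and its expansion by $\mathcal F_{j,N}$.

We have $I-\sum I_j=c\tau+\frac12H(\mu,\mu)$. Expanding $H(\xi,\xi)$ gives the exact identity
$$\mathcal Z_N\,\mathbb E\Phi(\xi)=e^{-N^2(I-\sum I_j)}\sum_{n_1+\dots+n_m=n}\Big(\prod_jZ^{M_j}_{n_j}[e^{-NV_j}\nu_j]\Big)\,\mathbb E_{\mathbf n}\big[\Phi(\xi)e^{H(\xi,\xi)/2}\big]\tag{16}$$
for bounded $\Phi$. Under $\mathbb E_{\mathbf n}$ the $m$ gases are independent, with $n_j$ particles each.

### Step 2. Boundary operators

Let $\Gamma=\partial S$, with arc length from $\mathfrak g$. For a function $w$ on $\Gamma$, let $w^\Gamma$ be its harmonic extension to both sides. The Neumann jump operator $\mathcal N$ is defined by
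$$q(w):=\mathcal D(w^\Gamma)=\frac1{4\pi}\oint_\Gamma w\,\mathcal Nw\,ds.$$
Its kernel is the constants. Modulo smoothing operators it equals $2\sqrt{-\partial_s^2}$ [LU], so $\zeta_{\mathcal N}(0)=-1$.

Put $\varpi(w)=\int w^\Gamma\omega$. This is a smooth density of mass one on $\Gamma$. Let $A$ be the integral operator on $\Gamma$ with kernel $-G$. Since $dd^cw^\Gamma=-\frac1{4\pi}\mathcal Nw\,ds$, we have
$$\frac1{4\pi}A\mathcal Nw=w-\varpi(w).$$
Pairing with $\varpi$ shows that $A\varpi$ is constant. Add a constant to $G$ so that $A\varpi=2\pi$. Then
$$A^{-1}=\frac{\mathcal N}{4\pi}+\frac{\varpi\otimes\varpi}{2\pi}>0,\qquad J:=\det{}_\zeta A^{-1}=\frac{2\det'\mathcal N}{|\Gamma|}.$$
Indeed $\det'(\mathcal N/4\pi)=4\pi\det'\mathcal N$, and the rank-one term contributes $1/(2\pi|\Gamma|)$. Here and below we use $\det_\zeta(P(1+T))=\det_\zeta P\cdot\det(1+T)$ for smoothing $T$.

Normalize each $G_j$ in the same way, and define $q_j,\varpi_j,A_j,J_j$ on $\partial S_j\subset M_j$. Choose the metric on $M_j$ to agree with $\mathfrak g$ near $S_j$.

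The gluing formula of [BFK] states that
$$\frac{\det'\Delta_M}{\operatorname{Area}(M)}=C_\Gamma\,\det\Delta_S\,\det\Delta_\Omega\,\frac{\det'\mathcal N}{|\Gamma|},$$
where $\log C_\Gamma$ is the integral of a local density on $\Gamma$. So $\mathcal T-\frac12\log J$ is a sum of contributions from neighbourhoods of the $S_j$. The same is true of $\mathcal D(u^S)-q(u)=\mathcal D_S(u-u^\Gamma)$. Therefore
$$\mathcal F_N+N^2I-\tfrac12q(u)-\tfrac12\log J=\sum_j\Big(\mathcal F_{j,N}+N^2I_j-\tfrac12q_j(u)-\tfrac12\log J_j\Big).\tag{17}$$

### Step 3. One component with excess charge

Let $s_j=n_j-N\tau_j$ be bounded, let $f$ be harmonic near $U_j$, and put $w=u+f$. Let $\xi_j=\xi|_{U_j}$. We claim that
$$\begin{aligned}\log\Big(Z^{M_j}_{n_j}[e^{-NV_j}\nu_j]\;\mathbb E_{\mathbf n}e^{\xi_j(f)}\Big)={}&\mathcal F_{j,N}-\frac12q_j(u)-\frac{s_j}2\log\frac N{2\pi}\\&+\frac12q_j(w)+s_j\varpi_j(w)-\pi s_j^2+o(1).\end{aligned}\tag{18}$$

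Drop the index $j$, and put $\epsilon=s/\tau$. Apply Theorem 1 on $M_j$ with parameter $N+\epsilon$ and measure $e^{f+\epsilon V}\nu$. The error is uniform for bounded $\epsilon$, because pointwise convergence of convex functions is locally uniform.

Using $\mu(V)=2I$ and $\int_Sdd^cV=\tau$, the left side of (18) becomes
$$\mathcal F_N-\frac s2\log\frac N{2\pi}+\epsilon^2I+\epsilon\mu(w)+\frac12\mathcal D(w^S+\epsilon V^S)-\frac12\mathcal D(u^S)+o(1).$$
Since $V=G\mu$ on $S$, every smooth $w_1$ satisfies
$$\mathcal D(w_1^S,V^S)=\mathcal D(w_1^S,G\mu)=\tau\varpi(w_1)-\mu(w_1).$$
Also $G\varpi=-2\pi$ on $S$, so $\varpi(V)=-2\pi\tau$. Finally $\mathcal D(w^S)-\mathcal D(u^S)=q(w)-q(u)$, because $f$ is harmonic. Substituting these three identities gives (18).

### Step 4. The Gaussian limit

Let $P$ and $P_0$ be the centred Gaussian measures on distributions $\sigma$ on $\Gamma$ with covariances $A^{-1}$ and $A_0^{-1}$, where $A_0=\bigoplus A_j$.

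For $\mathbf s\in\mathbb R^m$, condition $P$ on the event that the masses $\sigma(1_{\partial S_j})$ equal $s_j$. Multiply by the density of these masses at $\mathbf s$, and call the result $P^{\mathbf s}$. Define $P_0^{\mathbf s}$ likewise. The formula for $A_j^{-1}$ gives
$$\int e^{\sigma(w)}dP_0^{\mathbf s}=\prod_j\exp\Big(\frac12q_j(w)+s_j\varpi_j(w)-\pi s_j^2\Big).\tag{19}$$

It suffices to prove the theorem along subsequences on which every $N\tau_j$ converges modulo $1$. The possible vectors $(s_j)$ then converge to a translated lattice $\Sigma$ in the hyperplane $\sum s_j=0$.

Let $\mathcal H$ be the Hilbert space of $L^2$ harmonic functions on a small open neighbourhood of $U$. The form $H(\xi,\xi)$ is continuous on $\mathcal H^*$. Restriction to a smaller neighbourhood is compact. So by Lemma 9 the laws of $\xi$ in $\mathcal H^*$ are tight for the original gas. They are also tight under $\mathbb E_{\mathbf n}$ for bounded $\mathbf s$, by the change of parameter in Step 3.

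By (18) and (19), for each $\mathbf s\in\Sigma$ the normalized product measures in (16) therefore converge weakly to the image of $e^{\sigma(u)}P_0^{\mathbf s}$ in $\mathcal H^*$.

In (16) take $\Phi=\Phi_\Lambda=\min(1,(\Lambda-\|\xi\|)_+)$. Then $\Phi_\Lambda e^{H/2}$ is bounded and continuous, and only finitely many $\mathbf s$ contribute. Using (17) and $\sum s_j=0$, we get
$$\mathcal Z_Ne^{-\mathcal F_N}\,\mathbb E\Phi_\Lambda\longrightarrow e^{-q(u)/2}\Big(\frac{\prod J_j}J\Big)^{1/2}\sum_{\mathbf s\in\Sigma}\int\Phi_\Lambda\,e^{H(\sigma,\sigma)/2+\sigma(u)}\,dP_0^{\mathbf s}.$$
As $\Lambda\to\infty$, tightness gives $\mathbb E\Phi_\Lambda\to1$ uniformly in $N$. On the right, monotone convergence applies. So the limit also holds with $\Phi_\Lambda$ replaced by $1$.

The operator $A=A_0-H$ is positive, and $H$ is smoothing. The Gaussian change of measure gives
$$e^{H(\sigma,\sigma)/2}dP_0=\det(A_0^{-1}A)^{-1/2}dP=\Big(\frac J{\prod J_j}\Big)^{1/2}dP.$$
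The same identity holds between $P_0^{\mathbf s}$ and $P^{\mathbf s}$ for every $\mathbf s$, since these measures are weakly continuous in $\mathbf s$. Hence
$$\mathcal Z_Ne^{-\mathcal F_N}\longrightarrow e^{-q(u)/2}\sum_{\mathbf s\in\Sigma}\int e^{\sigma(u)}dP^{\mathbf s}.$$

Under $P$, the total mass $\sigma(1)$ has density $1$ at $0$. Conditionally on $\sigma(1)=0$, the field $\sigma$ is centred with variance $q$. Poisson summation in $s_1,\dots,s_{m-1}$ therefore turns the right side into the limit of
$$e^{-q(u)/2}\sum_he^{2\pi iN\mu(h)}\,e^{q(u+2\pi ih)/2}.$$
This expression is $\Theta_N$, since $q(h)=\mathcal D(h)$ and $q(u,h)=\mathcal D(u^S,h)$. Theorem 1 is proved. ∎

## 7. Proofs of the corollaries

*Proof of Corollary 2.* Choose a smooth function $a$ on $\mathbb C$ that vanishes near $S$ and equals $\log|z|^2$ near $\infty$. Then (1) is the regular gas on the sphere with
$$\tau=1,\qquad G=\log|z-w|^2-a(z)-a(w),\qquad V=Q-a,\qquad\nu=e^{-a}dA.$$
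On $S$ we have $u=-L/2$ and $K=-\frac12\nabla^2L\,d^2z$. By (3),
$$\mathcal T(S,\mathfrak g)-\mathcal T(S,\mathfrak g_0)=-\frac1{24}\mathcal D_S(L)-\oint_{\partial S}\Big(\frac{\kappa L}{24\pi}+\frac{\partial_nL}{16\pi}\Big)ds.$$
Substituting into Theorem 1 gives the expansion.

For (2), take $\mathfrak g_0=e^{2\sigma}|dz|^2$, with $\sigma=0$ on a large disc and $\sigma=-2\log|z|$ near $\infty$. Formulas (3) and (4) give the stated contribution of each bounded hole.

In the coordinate $1/w$, the exterior component is the unit disc with conformal factor $\tilde\sigma=\sigma\circ\psi+\log|\psi'|+2\log|w|$. Green's formula gives
$$\int|\nabla\tilde\sigma|^2+2\oint\tilde\sigma\,d\theta=\pi\int\Big|\frac{\psi''}{\psi'}\Big|^2dA-4\pi\log|\psi'(\infty)|+\text{const},$$
and $\oint\partial_n\tilde\sigma$ does not depend on $S$. By (3), this proves (2) up to an absolute constant. The Ginibre case $Q=|z|^2$, whose constant term is $\zeta'(-1)$, shows that this constant is zero. ∎

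*Proof of Corollary 3.* Replace $\nu$ by $e^f\nu$ in Theorem 1. This replaces $u$ by $u+f$, and $b$ by $b+Ct$. Poisson summation gives
$$\Theta_N=\Theta(b):=\det(2\pi C)^{-1/2}\sum_{x\in\mathbb Z^{m-1}}e^{-\frac12(x-b)\cdot C^{-1}(x-b)}.$$
Hence $\mathbb Ee^{t\cdot X}=e^{t\cdot b+\frac12t\cdot Ct}\,\Theta(b+Ct)/\Theta(b)$. Taking the ratio of the two partition functions gives
$$\log\mathbb Ee^{\xi(f)}=\frac12\mathcal D(f_0)+\mathcal D(u^S,f_0)+\frac12\int_Sdd^cf+\log\mathbb Ee^{\sum t_j(X_j-N\mu(S_j))}+o(1).$$
Apply this to all real multiples of $f$. ∎
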